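# Nearby cycles and Harish-Chandra series for all character sheaves on graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Tsai, Vilonen and Xue showed that every *cuspidal* character sheaf on a cyclically graded Lie algebra comes from a nearby-cycle construction. We extend their correspondence to *all* character sheaves, for every reductive group and every finite-order grading. We also compute the dimension of the endomorphism algebras that occur, and describe their modules by braid and Hecke relations. The main new tool is a biadjunction: Fourier-transformed nearby cycles are both left and right adjoint to restriction at a semisimple point.

## 1. Introduction

Let $G$ be a connected complex reductive group and $\theta$ an automorphism with $\theta^m=1$. Let $\mathfrak g=\bigoplus_{i\in\mathbb Z/m}\mathfrak g_i$ be the associated grading. Let $K$ be any group with $(G^\theta)^\circ\subset K\subset G^\theta$. Sheaves have complex coefficients.

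Let $\mathcal D(G)\subset D^b_K(\mathfrak g_1)$ consist of the constructible complexes with singular support in $\mathfrak g_1\times\mathfrak g_{-1}^{\rm nil}$, and let $\mathcal C(G)$ be its perverse heart. The Fourier–Sato transform is a t-exact equivalence
$$\mathbb F:D^b_K(\mathfrak g_{-1}^{\rm nil})\to\mathcal D(G).$$
A *character sheaf* is a simple object of $\mathcal C(G)$.

### 1.1. Previous results

For $m=1$, character sheaves are classified by Lusztig's generalized Springer correspondence [Lu].

For general $m$, the strongest uniform result on nearby cycles is [LTVX, Theorem B]. To a nil-supercuspidal datum $(\mathrm c,\chi)$ it attaches a Fourier-transformed nearby-cycle sheaf $\mathcal P_\chi^\dagger=\mathrm{IC}(\mathcal M_\chi)$. It puts the cuspidal character sheaves in bijection with the simple modules of the algebras $\mathrm{End}(\mathcal M_\chi)$. The proof uses an adjunction formula, which is an equality of dimensions for simple objects. The data $(\mathrm c,\chi)$ are classified in [LVX].

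The local systems $\mathcal M_\chi$ have been computed by Grinberg's method [Gr, GVX] for stable gradings [VX2, X] and for classical gradings of type I [VX3]. The unstable exceptional gradings are left to a sequel in [X].

Beyond the cuspidal case, all character sheaves of classical symmetric pairs were found by an exhaustion method; see [VX1]. Liu [Li2] showed that the character sheaves with nilpotent support are the constituents of parabolic inductions of supercuspidal ones with nilpotent support. There is also a parametrization of a different kind, by modules of double affine Hecke algebras [LY, Li1].

Vilonen and Xue state the expectation that nearby cycles suffice to determine all character sheaves [VX3, §2.3]. We prove this in a precise form.

### 1.2. Results

Call $L$ *admissible* if $L=Z_G(s)$ for a semisimple $s\in\mathfrak g_1$. This is a $\theta$-stable Levi subgroup, but usually not a Levi factor of a $\theta$-stable parabolic. Put
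$$K_L=K\cap L,\qquad W_L=N_K(L)/K_L,\qquad \mathfrak z=Z(\mathfrak l)\cap\mathfrak g_1,\qquad \mathfrak z^\circ=\{z\in\mathfrak z: Z_G(z)=L\},$$
$$d=\dim K/K_L=\dim\mathfrak g_1-\dim\mathfrak l_1,\qquad \mathrm{sgn}=\det(\mathfrak g_0/\mathfrak l_0):N_K(L)\to\{\pm1\}.$$
The set $\mathfrak z^\circ$ is the complement of the root hyperplanes in $\mathfrak z$, and the finite group $W_L$ acts freely on it. We define $\mathcal D(L)$ and $\mathcal C(L)$ using the group $K_L$.

*Restriction.* For $s\in\mathfrak z^\circ$, let $\nu_s$ denote specialization at $s$, and put
$$R_LF=\nu_s(F|_{\mathfrak l_1})[-d].$$

*Induction.* Choose a semisimple $\xi\in\mathfrak g_{-1}$ with $Z_G(\xi)=L$. The fibre of $\mathfrak g_{-1}\to\mathfrak g_{-1}/\!/K$ through $\xi$ is $K\times^{K_L}(\xi+\mathfrak l_{-1}^{\rm nil})$. For $C\in D^b_{K_L}(\mathfrak l_{-1}^{\rm nil})$, let $C_\xi$ be the $K$-equivariant complex on this fibre that restricts to $C[d]$. Let $\psi$ be the nearby-cycle functor for the degeneration by scaling (§2.2). Put
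$$I_LB=\mathbb F\,\psi(C_\xi),\qquad\text{where } C=\mathrm{sgn}\otimes\mathbb F^{-1}B .$$

**Theorem A.** *The functors $R_L:\mathcal D(G)\to\mathcal D(L)$ and $I_L:\mathcal D(L)\to\mathcal D(G)$ are t-exact, transitive, and independent of $s$ and $\xi$ up to isomorphism. The functor $I_L$ is both left and right adjoint to $R_L$.*

A *bi-orbital datum* is a pair $(L,B)$, where $L$ is admissible and $B\in\mathcal C(L)$ is a character sheaf supported on $\mathfrak z+\mathfrak l_1^{\rm nil}$. Thus $B=\mathrm{IC}(\mathfrak z\times\mathcal O,\mathbb C\boxtimes\mathcal E)$ for an irreducible equivariant local system $\mathcal E$ on a nilpotent $K_L$-orbit $\mathcal O$. We assume no cuspidality, cleanness or distinguishedness. Let $W_B\subset W_{\mathcal O}\subset W_L$ be the stabilizers of $B$ and of $\mathcal O$, and put $S=K(\mathfrak z^\circ+\mathcal O)$.

**Theorem B.** *Let $(L,B)$ be a bi-orbital datum.*

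1. *$R_LI_LB\cong\bigoplus_{w\in W_L}{}^wB$.*
2. *$I_LB=\mathrm{IC}(S,\mathcal M_B)$ for a local system $\mathcal M_B$ of rank $|W_{\mathcal O}|\operatorname{rk}\mathcal E$.*
3. *The simple subobjects and the simple quotients of $I_LB$ form the same set $\mathrm{Char}(L,B)$ of isomorphism classes. Every character sheaf lies in $\mathrm{Char}(L,B)$ for exactly one $K$-conjugacy class of data.*
4. *The algebra $\mathcal H_B=\mathrm{End}(I_LB)^{\rm op}$ is a Frobenius algebra of dimension $|W_B|$.*
5. *The functors $\mathrm{Hom}(I_LB,-)$ give a bijection*
$$\{\text{character sheaves on }\mathfrak g_1\}\ \longleftrightarrow\ \bigsqcup_{(L,B)/K}\mathrm{Irr}\,\mathcal H_B .$$

Let $\mathrm{Loc}_B$ be the category of $K$-equivariant local systems on $S$ whose restriction to $s+N_K(L)\mathcal O$ involves only conjugates of $\mathcal E$. By Clifford theory (§5.3), it is the category of finite-dimensional modules over a twisted group algebra
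$$\mathcal A_B=\mathbb C_\natural[\pi_1(\mathfrak z^\circ/W_B)],$$
where the cocycle $\natural$ is inflated from $W_B$.

For a root hyperplane $H\subset\mathfrak z$, let $e_H\ge1$ be the order of its pointwise stabilizer in $W_B$. Let $T_H\in\mathcal A_B$ be a braid reflection around $H$, scaled so that $T_H^{e_H}$ is a meridian of $H$ in $\pi_1(\mathfrak z^\circ)$.

**Theorem C.** *There are monic polynomials $p_H$ of degree $e_H$, determined by the datum $(L,B)$ inside $Z_G(H)$, with the following properties.*

1. *Every root of $p_H$ is a $2e_H$-th root of unity.*
2. *For $\mathcal L\in\mathrm{Loc}_B$, the sheaf $\mathrm{IC}(S,\mathcal L)$ has nilpotent singular support if and only if every $p_H(T_H)$ acts by zero.*
3. *$\mathcal H_B$ is the largest finite-dimensional quotient of $\mathcal A_B/(p_H(T_H))_H$, and $\mathcal M_B$ corresponds to the regular $\mathcal H_B$-module.*
4. *Suppose $\natural$ is a coboundary on the subgroup $W_B^0\subset W_B$ generated by reflections. Then $\mathcal H_B=\mathcal A_B/(p_H(T_H))_H$, and this is a crossed product of a Broué–Malle–Rouquier Hecke algebra of $W_B^0$ by $W_B/W_B^0$.*

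We do not compute the individual polynomials $p_H$ or the cocycle.

**Comparison with [LTVX].** By definition, each $\mathcal P_\chi^\dagger$ is $I_LB$ for a special bi-orbital datum. By [LTVX], the series of these special data consist exactly of the cuspidal character sheaves. Theorem B supplies all the other series. Theorem A replaces the numerical adjunction formula by a two-sided adjunction of derived functors. Theorems B(4) and C add to what is known even for cuspidal sheaves, since they cover spin groups and unstable exceptional gradings. Our proofs do not use the main theorems of [LTVX].

We also obtain a proof of the following statement, which is announced in [VX3, §2.3].

**Corollary D.** *Let $A$ be a simple $K$-equivariant perverse sheaf on any fibre of $\mathfrak g_{-1}\to\mathfrak g_{-1}/\!/K$. Then $\mathbb F\psi A$ is the IC extension of a local system.*

**Sources of ideas.** The passage from biadjoint functors to series and twisted Hecke algebras follows the theory for rational Cherednik algebras, due to Bezrukavnikov–Etingof, Shan, Losev and Losev–Shelley-Abrahamson [BE, Sh, Lo1, LS]. The codimension-two argument in §6 is modelled on [Lo2]. The use of Morse theory on the fibres goes back to [Gr], and the sign character already appears in [GVX]. Our main geometric input is the family of Morse functions in §3.

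## 2. Preliminaries

### 2.1. Hermitian structure

Fix a $\theta$-stable maximal compact subgroup $G_c\subset G$. Fix a $(G,\theta)$-invariant symmetric form $\langle\,,\rangle$ that is negative definite on $\mathrm{Lie}\,G_c$. Let $x\mapsto x^*$ be the antilinear map equal to $-1$ on $\mathrm{Lie}\,G_c$. It exchanges $\mathfrak g_i$ and $\mathfrak g_{-i}$, and $[x,y]^*=[y^*,x^*]$. The form $(x,y)=\langle x,y^*\rangle$ is a Hermitian inner product. The Jacobi identity gives the familiar formula
$$([x,x^*],[y,y^*])=|[x,y^*]|^2-|[x,y]|^2.\tag{2.1}$$

Call $x$ *normal* if $[x,x^*]=0$. Normal elements are semisimple, so a normal nilpotent element is zero. The group $U=K\cap G_c$ is maximal compact in $K$. We use the following facts.

- For $x\in\mathfrak g_1$, the orbit $Kx_s$ is the unique closed orbit in $\overline{Kx}$. There are finitely many nilpotent orbits [Vin].
- The normal elements of a semisimple $K$-orbit form exactly one $U$-orbit [KN].
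- The forgetful functor $D^b_K\to D^b_U$ is fully faithful [BL, 3.7.3].

After conjugating by $K$, we may therefore assume that a given admissible $\mathfrak l$ is $*$-stable. Then $\mathfrak z$ consists of normal elements, $U_L=U\cap L$ is maximal compact in $K_L$, and the possible $\xi$ are the elements $s^*$ with $s\in\mathfrak z^\circ$.

### 2.2. Nearby cycles

For a complex $A$ on a vector space $E$, put
$$\psi A=(Rj_*\rho^*A)|_{t=0}.$$
Here $j:E\times\mathbb R_{>0}\hookrightarrow E\times\mathbb R_{\ge0}$ and $\rho(v,t)=v/t$. The complex $\psi A$ is conic, and $\psi A=A$ if $A$ is conic.

For algebraically constructible $A$, this is the usual nearby-cycle complex of the family of dilates of $A$. So $\psi$ is t-exact, and it commutes with Verdier duality $\mathbb D$ and with external products [Il, §4; Sc]. The complex $\psi(C_\xi)$ is supported on $\mathfrak g_{-1}^{\rm nil}$.

The set $K\xi\cap\mathfrak l$ lies in finitely many closed $L$-orbits, and $\{w\xi\}$ is one of them for each $w\in W_L$. Hence
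$$\text{near } w\xi,\ \ C_\xi|_{\mathfrak l_{-1}}\text{ is the translate of }{}^wC[d].\tag{2.2}$$

### 2.3. Restriction

Put
$$\mathfrak l_1^\circ=\{x\in\mathfrak l_1:\mathrm{ad}\,x\text{ is invertible on }\mathfrak g/\mathfrak l\}=\{x\in\mathfrak l_1:Z_G(x_s)\subset L\}.$$
The action map $K\times\mathfrak l_1^\circ\to\mathfrak g_1$ is a submersion. So, on equivariant complexes, $F\mapsto F|_{\mathfrak l_1^\circ}[-d]$ is t-exact and commutes with duality and with IC extension.

Equivariance gives $[x,\eta]=0$ for $(x,\eta)\in SS(F)$. If $x\in\mathfrak l_1^\circ$, this forces $\eta\in\mathfrak l_{-1}$. Therefore
$$SS(F)_x=SS(F|_{\mathfrak l_1})_x\qquad(x\in\mathfrak l_1^\circ).\tag{2.3}$$

For $s\in\mathfrak z^\circ$, let $\Omega_s$ be the set of $y\in\mathfrak l_1$ such that every eigenvalue of $\mathrm{ad}_{\mathfrak g}\,y$ is smaller in modulus than every nonzero eigenvalue of $\mathrm{ad}\,s$. This set is open, $K_L$-stable and star-shaped. Membership in it depends only on $y_s$, and $s+\Omega_s\subset\mathfrak l_1^\circ$.

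**Lemma 2.1.** *For $F\in\mathcal D(G)$ we have $R_LF\in\mathcal D(L)$. Translation gives a natural isomorphism*
$$F|_{s+\Omega_s}\cong R_LF[d]\,|_{\Omega_s}.$$
*The functor $R_L$ is t-exact, commutes with $\mathbb D$, is transitive, and is independent of $s$ up to isomorphism.*

*Proof.* A nilpotent $\eta$ lies in $[\mathfrak g,\eta]$. So $\langle y,\eta\rangle=0$ whenever $[y,\eta]=0$.

Pull $F$ back to $\{(y,t):t>0,\ ty\in\Omega_s\}$ by the submersion $(y,t)\mapsto s+ty$. By (2.3) and the preceding remark, every covector in the singular support of the pullback has zero $dt$-component. The fibres of the projection to $\mathfrak l_1$ are nonempty intervals, so the complex descends to $\mathfrak l_1$ [KS, 5.4.5, 3.3.9]. Letting $t\to0$ identifies the descended complex with $\nu_s(F|_{\mathfrak l_1})$. Setting $t=1$ gives the stated isomorphism.

Since $R_LF$ is conic, (2.3) shows that it lies in $\mathcal D(L)$. Specialization is t-exact and commutes with duality, so the same holds for $R_L$.

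Write $R^G_s$ to show the choices. For semisimple $s'\in s+\Omega_s$, the local isomorphism gives $R^G_{s'}\cong R^L_{s'-s}R^G_s$. If $s'-s\in\mathfrak z$, then $R^L_{s'-s}\cong\mathrm{id}$, because objects of $\mathcal D(L)$ are conic and pulled back from $\mathfrak l_1/\mathfrak z$. As $\mathfrak z^\circ$ is connected, independence of $s$ follows. Transitivity follows from the same formula. ∎

## 3. Morse theory on $\mathfrak g_1\times\mathfrak g_1$

Put $V=\mathfrak g_1$ and $E=V\times V$. We identify real covectors with vectors by $\mathrm{Re}(\,,)$.

We use $\eta\mapsto\eta^*$ to regard complexes on $\mathfrak g_{-1}$ as complexes on $V$. This map is real linear and $U$-equivariant. It respects Jordan decompositions and takes $K$-orbits to $K$-orbits. For a $K$-equivariant complex $A$ of either origin,
$$(x,v)\in SS(A)\ \Longrightarrow\ [x,v^*]=0.\tag{3.1}$$

For $-1\le\lambda\le1$, define $U$-invariant functions on $E$ by
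$$r=|x|^2+|y|^2,\qquad q_\lambda=2\,\mathrm{Re}(x,y)-\lambda r.$$
Then $|q_\lambda|\le2r$ and $dq_\lambda=2(y-\lambda x,\ x-\lambda y)$.

The set $\{q_0\ge0\}$ is the kernel of the Fourier–Sato transform, and $\{q_1\ge0\}$ is the diagonal. We have $\mathbb DA\boxtimes A'=R\mathcal Hom(\mathrm{pr}_1^*A,\mathrm{pr}_2^!A')$. So for conic constructible $A,A'$, by [KS, 3.4.4, §3.7],
$$H_U^\bullet(E,\{q_0<0\};\mathbb DA\boxtimes A')=\mathrm{Hom}^\bullet(A,\mathbb FA'[\dim V]),\tag{3.2}$$
$$H_U^\bullet(E,\{q_1<0\};\mathbb DA\boxtimes A')=\mathrm{Hom}^\bullet(A,A').\tag{3.3}$$

We compute these groups by perturbing $\lambda$. For $\mathcal K\in D^b_U(E)$ and $p\in E$, put
$$\mathrm{Crit}_\lambda(\mathcal K)=\{p:dq_\lambda(p)\in SS(\mathcal K)\},\qquad M_\lambda(\mathcal K,p)=H^\bullet_{U_p}\big((R\Gamma_{\{q_\lambda\ge q_\lambda(p)\}}\mathcal K)_p\big).$$

**Lemma 3.1.** *Let $0<|\lambda|<1$, and let $A,A'$ be $K$-equivariant. If $(x,y)\in\mathrm{Crit}_\lambda(A\boxtimes A')$, then $x,y,x^*,y^*$ commute pairwise. In particular, every linear combination of $x$ and $y$ is normal.*

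*Proof.* By (3.1), $[x,y^*]=\lambda[x,x^*]$ and $[y,x^*]=\lambda[y,y^*]$. Apply $*$ to the first equation and compare with the second. This gives $[x,x^*]=[y,y^*]=:h$. Now (2.1) reads
$$(1-\lambda^2)|h|^2+|[x,y]|^2=0.$$
So $h=0$ and $[x,y]=0$, and then $[x,y^*]=0$. ∎

**Lemma 3.2.** *Let $\lambda_0\in(\alpha,\beta)$, $\lambda_0\le\lambda_1\le\beta$ and $T_0\ge T_1$. Put $O_i=\{q_{\lambda_i}<-T_i\}$. Suppose $O_1\cap\mathrm{Crit}_\mu(\mathcal K)=\emptyset$ for all $\mu\in(\alpha,\beta)$. Then $R\Gamma(O_1,\mathcal K)\to R\Gamma(O_0,\mathcal K)$ is an isomorphism.*

*Proof.* The map $\pi=(q_0,r):E\to\mathbb R^2$ is proper, and each $q_\mu$ is a linear form on $\mathbb R^2$. Let $\gamma=\{q_\alpha\le0,\ q_\beta\le0\}$, a closed convex proper cone in $\mathbb R^2$. Let $P_0$ be the half-plane defining $O_0$. Let $P_1$ be the union of $P_0$ with the half-plane defining $O_1$. Then $\pi^{-1}P_i=O_i$, and:

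- $P_i+\gamma=P_i$;
- $(z+\gamma)\setminus P_0$ is compact for every $z$;
- over $P_1$, the set $SS(R\pi_*\mathcal K)$ misses $\mathrm{Int}(-\gamma^\circ)=\mathbb R_{>0}\{dq_\mu:\alpha<\mu<\beta\}$, by [KS, 5.4.4].

These are the hypotheses of the propagation theorem [KS, 5.2.1]. Its conclusion is that restriction of sections of $R\pi_*\mathcal K$ from $P_1$ to $P_0$ is an isomorphism. ∎

**Proposition 3.3.** *Let $\beta\in\{0,1\}$, $J=(\beta-1,\beta)$ and $\lambda\in J$. Assume:*

- *$\bigcup_{\mu\in J'}\mathrm{Crit}_\mu(\mathcal K)$ is bounded for every compact $J'\subset J$;*
- *$\mathrm{Crit}_\mu(\psi\mathcal K)\subset\{0\}$ for all $\mu\in J$;*
- *$\mathrm{Crit}_\lambda(\mathcal K)$ lies in a union of distinct orbits $Up_1,\dots,Up_k$.*

*Then $H^\bullet_U(E,\{q_\beta<0\};\psi\mathcal K)$ is the cohomology of a complex that is an iterated extension of $k$ complexes with cohomology $M_\lambda(\mathcal K,p_i)$. For $k=0$ it vanishes. For $k=1$ it is isomorphic to $M_\lambda(\mathcal K,p_1)$, naturally in $\mathcal K$.*

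*Proof.* **Step 1: removing $\psi$.** Put
$$\Pi(\mathcal K)=\varinjlim_{\mu\downarrow\lambda,\ T\to\infty}H^\bullet_U(E,\{q_\mu<-T\};\mathcal K).$$
We claim that
$$\Pi(\mathcal K)=H_U^\bullet(\{r\le1\},\{r=1,\ q_\lambda\le0\};\psi\mathcal K).\tag{3.4}$$
In $E\times\mathbb R_{\ge0}$, the two compact sets on the right have fundamental systems of neighbourhoods
$$\{r<1+\epsilon,\ t<\epsilon\},\qquad\{|r-1|<\epsilon,\ q_{\lambda+\epsilon}<0,\ t<\epsilon\}.$$
The map $\rho$ sends their parts with $t>0$ onto $E$ and onto
$$N_\epsilon=\{q_{\lambda+\epsilon}<0,\ r>(1-\epsilon)/\epsilon^2\},$$
and its fibres are open intervals. By [KS, 3.3.9], the right side of (3.4) is $\varinjlim H_U^\bullet(E,N_\epsilon;\mathcal K)$.

For large $T$ we have $\{q_{\lambda+\epsilon}<-T\}\subset N_\epsilon$. Conversely, given $\mu>\lambda$ and $T$, we have $N_\epsilon\subset\{q_\mu<-T\}$ for small $\epsilon$, because $q_\mu=q_{\lambda+\epsilon}-(\mu-\lambda-\epsilon)r$. This proves (3.4). Since $\psi\psi=\psi$, we get $\Pi(\mathcal K)=\Pi(\psi\mathcal K)$.

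**Step 2: the limit stabilizes.** Choose $\delta>0$ with $[\lambda-\delta,\lambda+\delta]\subset J$. Choose $r_0>0$ such that $\mathrm{Crit}_\mu(\mathcal K)\subset\{r<r_0\}$ for $|\mu-\lambda|\le\delta$. Fix $T>2r_0$. No set $\{q_\mu\le-T\}$ meets $\{r\le r_0\}$, so Lemma 3.2 gives
$$\Pi(\mathcal K)=H_U^\bullet(E,\{q_\lambda<-T\};\mathcal K).$$
The same holds for $\psi\mathcal K$. For $\psi\mathcal K$, Lemma 3.2 also lets us replace $\{q_\lambda<-T\}$ by $\{q_\beta<0\}$. Hence
$$H^\bullet_U(E,\{q_\beta<0\};\psi\mathcal K)=H_U^\bullet(E,\mathcal K_T),\qquad\text{where }\mathcal K_T=R\Gamma_{\{q_\lambda\ge-T\}}\mathcal K.$$

**Step 3: a proper Morse function.** Choose a smooth function $\kappa$ that vanishes on $(-\infty,r_0]$, satisfies $0\le\kappa'\le\delta$, and tends to $+\infty$. Put $g=q_\lambda+\kappa(r)$. This function is proper and bounded below on $\mathrm{supp}\,\mathcal K_T$. At each point, $dg=dq_\mu$ with $\mu=\lambda-\kappa'(r)$.

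Where $q_\lambda>-T$, it follows that $dg\in SS(\mathcal K_T)$ exactly on $\mathrm{Crit}_\lambda(\mathcal K)$. Near that set, $g=q_\lambda$.

Where $q_\lambda=-T$, we have $dq_\lambda\notin SS(\mathcal K)$. So [KS, 5.4.14] gives $SS(\mathcal K_T)\subset SS(\mathcal K)-\mathbb R_{\ge0}\,dq_\lambda$ there. For $c\ge0$, the covector $dg+c\,dq_\lambda$ is a positive multiple of some $dq_\mu$ with $|\mu-\lambda|\le\delta$, so it is not in $SS(\mathcal K)$. Thus $dg\notin SS(\mathcal K_T)$ at these points.

The proposition now follows from the microlocal Morse lemma [KS, 5.4.17] and proper base change for $g$. All the maps used are canonical maps between cohomology groups of $U$-invariant sets. They are therefore equivariant and natural. ∎

Next we compare local Morse groups with those for $L$, which we denote by $M^L_\lambda$.

**Proposition 3.4.** *Let $\mathcal K=A\boxtimes A'$ with $A,A'$ $K$-equivariant. Let $p=(s_1,s_2)\in\mathfrak z^\circ\times\mathfrak z^\circ$, and put $\mathcal K_L=\mathcal K|_{\mathfrak l_1\times\mathfrak l_1}$. Naturally in $A$ and $A'$,*
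$$M_\lambda(\mathcal K,p)\cong\begin{cases}M^L_\lambda(\mathrm{sgn}\otimes\mathcal K_L[-d],\,p),&-1<\lambda<0,\\ M^L_\lambda(\mathcal K_L[-2d],\,p),&0<\lambda<1.\end{cases}$$

*Proof.* The stabilizer of $p$ is $U_L$. Let $\mathfrak n=\{a\in\mathfrak g_0\cap\mathfrak l^\perp:a=a^*\}$. This is a real form of $\mathfrak g_0\cap\mathfrak l^\perp$. It has real dimension $d$, and $U_L$ acts on its orientations by $\mathrm{sgn}$.

**A slice.** Consider the $U_L$-equivariant map
$$\mathfrak n^3\times\mathfrak l_1^2\to E,\qquad(v,u_1,u_2;x,y)\mapsto(e^{iv}e^{u_1}x,\ e^{u_2}y).$$
We have $\mathfrak g_1=\mathfrak l_1\oplus[\mathfrak n\otimes\mathbb C,s_j]$ for $j=1,2$. So near $(0;p)$ this map is a slice to the orbit $Up$, and we may compute on it. The pullback of $\mathcal K$ is constant along $\mathfrak n^3$, so it is canonically the pullback of $\mathcal K_L$.

Since $[\mathfrak n,\mathfrak l]\perp\mathfrak l$, the derivative of $q_\lambda$ in the $\mathfrak n^3$ directions vanishes on all of $0\times\mathfrak l_1^2$.

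**The Hessian in the $\mathfrak n^3$ directions.** Put $X=u_1+u_2+iv$ and $D_{jk}=\mathrm{ad}\,s_k^*\,\mathrm{ad}\,s_j$. For all $a$ we have $([a,s_j],s_k)=\langle a,[s_j,s_k^*]\rangle=0$. So the commutator terms in the Campbell–Hausdorff formula contribute nothing to second order. The quadratic term of $q_\lambda$ at $p$ is therefore
$$Q=\mathrm{Re}\langle X,D_{12}X\rangle-2\lambda\big(\langle u_1,D_{11}u_1\rangle+\langle u_2,D_{22}u_2\rangle\big).$$

On the $Z(\mathfrak l)$-weight spaces of weights $\pm\alpha$, the operator $D_{jk}$ acts by $\alpha(s_j)\overline{\alpha(s_k)}$. So the joint eigenspaces of the $D_{jk}$ in $\mathfrak g_0\cap\mathfrak l^\perp$ are $*$-stable, $U_L$-stable and mutually orthogonal. On one of them, let $a_1,a_2>0$ and $c$ be the eigenvalues of $D_{11},D_{22}$ and $D_{12}$. Then $|c|^2=a_1a_2$.

Put $u=u_1+u_2$ and $u'=a_1u_1-a_2u_2$. On this eigenspace, $Q$ is the tensor product of the inner product with the ternary form
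$$\Big[\mathrm{Re}\big(c(u+iv)^2\big)-\lambda\frac{2a_1a_2}{a_1+a_2}u^2\Big]-\frac{2\lambda}{a_1+a_2}u'^2 .$$
The form $\mathrm{Re}(c(u+iv)^2)$ has eigenvalues $\pm|c|$, and $2a_1a_2/(a_1+a_2)\le|c|$. As $|\lambda|<1$, the bracket has signature $(1,1)$.

Thus $Q$ is nondegenerate. As a $U_L$-module, its negative space $N_-$ is $\mathfrak n$ for $\lambda<0$, and $\mathfrak n\oplus\mathfrak n$ for $\lambda>0$.

**Splitting off $Q$.** Apply the equivariant Morse lemma with parameters in $\mathfrak l_1^2$. Locally it gives
$$q_\lambda-q_\lambda(p)=h+|n_+|^2-|n_-|^2,\qquad h=q_\lambda|_{\mathfrak l_1^2}-q_\lambda(p).$$
Use product neighbourhoods on which $n_-$ ranges over a ball of radius $\epsilon$ and $|h|<\epsilon^2$. The set where the function is negative retracts, over $\mathfrak l_1^2$, onto $\{n_+=0,\ h<|n_-|^2\}$. By Mayer–Vietoris, this set has the same cohomology as $\{h<0\}\cup\{n_-\ne0\}$, with coefficients in any pullback from $\mathfrak l_1^2$.

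So we are computing cohomology with support in $\{n_-=0,\ h\ge0\}$. This is $(R\Gamma_{\{h\ge0\}}\mathcal K_L)_p\otimes\mathrm{or}(N_-)[-\dim N_-]$, as claimed. ∎

## 4. Proof of Theorem A

Let $F\in\mathcal D(G)$ and $B\in\mathcal D(L)$. Put $C=\mathrm{sgn}\otimes\mathbb F^{-1}B$, $s=\xi^*$ and
$$\mathcal K=\mathbb DF\boxtimes C_\xi .$$
Since $F$ is conic, $\psi\mathcal K=\mathbb DF\boxtimes\psi C_\xi$.

Let $-1<\lambda<0$, and let $(x,y)$ be a critical point for $\mathcal K$ or for $\psi\mathcal K$. The covector $y-\lambda x$ lies in $SS(\mathbb DF)$, so it is nilpotent. It is also normal, by Lemma 3.1. Hence $y=\lambda x$.

Moreover, $y$ is a normal element of the support of the second factor. So $y\in Us$ in the case of $\mathcal K$, and $y=0$ in the case of $\psi\mathcal K$.

Thus Proposition 3.3 applies with $\beta=0$ and the single orbit of $p=(s/\lambda,s)$. Fix $\lambda=-1/2$. By (3.2) and Proposition 3.4,
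$$\mathrm{Hom}^\bullet(F,I_LB[\dim\mathfrak g_1])\cong M^L_\lambda(\mathrm{sgn}\otimes\mathcal K_L[-d],p).\tag{4.1}$$

By Lemma 2.1 and (2.2), near $p$ the complex $\mathcal K_L$ is the translate of $(\mathbb DR_LF\boxtimes C)[2d]$. On the support of the latter we have $y\in[\mathfrak l,\mathfrak l]$, which is orthogonal to $s$. So on this support
$$q_\lambda(s/\lambda+x,\ s+y)=q_\lambda(p)+q_\lambda(x,y).$$
The right side of (4.1) is therefore $M_\lambda^L(\mathbb DR_LF\boxtimes\mathbb F^{-1}B[d],\,0)$.

This last complex is conic, and by the argument above its only possible critical point is $0$. Proposition 3.3 and (3.2), applied to $L$, identify the group with $\mathrm{Hom}^\bullet(R_LF,B[\dim\mathfrak l_1+d])$. The shifts agree, so
$$\mathrm{Hom}(F,I_LB)\cong\mathrm{Hom}(R_LF,B).$$
All auxiliary choices can be made independently of $F$ and $B$, so this isomorphism is natural in both.

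Hence $I_L$ is right adjoint to $R_L$ for every $\xi$. By Lemma 2.1 and uniqueness of adjoints, $I_L$ is independent of $\xi$ and transitive. It is t-exact by construction.

The functor $\mathbb F$ commutes with $\mathbb D$ up to the antipodal map. So $\mathbb D$ intertwines the inductions defined by $\xi$ and by $-\xi$, and therefore $\mathbb DI_L\cong I_L\mathbb D$. Dualizing the adjunction gives $\mathrm{Hom}(I_LB,F)\cong\mathrm{Hom}(B,R_LF)$. ∎

## 5. Proof of Theorem B

Fix a bi-orbital datum $(L,B)$, and keep the notation $C$, $\xi$, $s$. Put
$$\widetilde{\mathcal O}=N_K(L)\mathcal O,\qquad Y=\{x\in\mathfrak g_1:x_s\in K\mathfrak z\}.$$
Comparing dimensions of centralizers gives
$$Y\cap\mathfrak l_1^\circ=\mathfrak z^\circ+\mathfrak l_1^{\rm nil},\qquad S\cap\mathfrak l_1^\circ=\mathfrak z^\circ+\widetilde{\mathcal O}.$$
By §2.3 and the Jordan decomposition, $S$ is smooth and locally closed, and
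$$S\cong K\times^{N_K(L)}(\mathfrak z^\circ\times\widetilde{\mathcal O}).\tag{5.1}$$

### 5.1. The Mackey formula

Let $L'=Z_G(s')$ be admissible, with $s'$ normal. Let $P\in\mathcal C(L')$ be arbitrary, and put $C'=\mathrm{sgn}\otimes\mathbb F^{-1}P$ and $\xi'=s'^*$. Theorem A gives
$$\mathrm{Hom}^\bullet(P,R_{L'}I_LB)=\mathrm{Hom}^\bullet(\psi C'_{\xi'},\psi C_\xi).\tag{5.2}$$
We compute the right side by (3.3) and Proposition 3.3, with $\beta=1$ and $\mathcal K=\mathbb DC'_{\xi'}\boxtimes C_\xi$.

Let $0<\lambda<1$. By Lemma 3.1, $\mathrm{Crit}_\lambda(\psi\mathcal K)\subset\{0\}$ and $\mathrm{Crit}_\lambda(\mathcal K)\subset Us'\times Us$.

Suppose $(x,s)$ is critical for $\mathcal K$. By (2.2) and (2.3), the covector $x-\lambda s$ lies in $SS(C)_0$. The covectors in $SS(C)$ lie, up to sign, in the support of $\mathbb FC$ [KS, 5.5.5]. Since $B$ is bi-orbital, they have semisimple part central in $\mathfrak l$. But $x-\lambda s$ is normal. Hence $x\in\mathfrak z$.

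If $s'\notin K\mathfrak z$, there are no critical points. Then (5.2) vanishes for all $P$, so $R_{L'}I_LB=0$. A closed $K$-stable set contains the semisimple parts of its elements. So Lemma 2.1 gives
$$\mathrm{supp}\,I_LB\subset Y.\tag{5.3}$$

Now take $s'=s$. Any element of $K$ that moves $s$ into $\mathfrak z$ normalizes $L$. So the critical set lies in the distinct orbits $U\cdot(s,ws)$, for $w\in W_L$.

By (2.2), near $(s,ws)$ the complex $\mathcal K_L$ is the translate of $(\mathbb DC'\boxtimes{}^wC)[2d]$. On its support, translation changes $q_\lambda$ only by a constant. Apply Proposition 3.4, and then Proposition 3.3 and (3.3) for $L$. This gives
$$M_\lambda(\mathcal K,(s,ws))=\mathrm{Hom}^\bullet(C',{}^wC)=\mathrm{Hom}^\bullet(P,{}^wB).$$

The category $\mathcal C(L)\simeq\mathrm{Perv}_{K_L}(\mathfrak l_{-1}^{\rm nil})$ has enough projectives, because there are finitely many orbits [Vil, §4.3]. (For disconnected $K_L$, induce from the identity component.) Take $P$ projective. The groups $\mathrm{Hom}^\bullet(P,{}^wB)$ then vanish in degrees $-1$ and $1$. The long exact sequences give
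$$\dim\mathrm{Hom}(P,R_LI_LB)=\sum_{w\in W_L}\dim\mathrm{Hom}(P,{}^wB).$$
So the composition factors of $R_LI_LB$, with multiplicity, are the ${}^wB$.

The orbits $w\mathcal O$ all have the same dimension. Hence $\mathfrak z\times\widetilde{\mathcal O}$ is open in the support of $R_LI_LB$, and no composition factor is supported on its boundary. So $R_LI_LB$ is the IC extension of an equivariant local system on $\mathfrak z\times\widetilde{\mathcal O}$. Such local systems are semisimple, since the equivariant fundamental groups are finite. This proves (1).

### 5.2. The series

The sets $s+\Omega_s$, for $s\in\mathfrak z^\circ$, cover $Y\cap\mathfrak l_1^\circ$. So (1), (5.3) and Lemma 2.1 show that $S$ is open in $\mathrm{supp}\,I_LB$. They also show that $I_LB|_S=\mathcal M_B[\dim S]$, where $\mathcal M_B\in\mathrm{Loc}_B$ has rank $|W_{\mathcal O}|\operatorname{rk}\mathcal E$.

Let $F$ be a simple subobject or quotient of $I_LB$. By exactness, $R_LF$ is a direct summand of $\bigoplus_w{}^wB$. By adjunction, it contains $B$. In particular $F|_S\neq0$. So $I_LB$ has no nonzero subobject or quotient supported off $S$, which proves (2).

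For such $F$, both $\mathrm{Hom}(B,R_LF)$ and $\mathrm{Hom}(R_LF,B)$ are nonzero. So $F$ is both a quotient and a subobject of $I_LB$.

Moreover, $F$ determines $(L,B)$ up to conjugacy. Indeed, by (5.3), the smallest centralizers of semisimple elements of $\mathrm{supp}\,F$ are the $K$-conjugates of $L$. Then $R_LF$ determines the $W_L$-orbit of $B$.

Now let $F$ be any character sheaf. Choose a semisimple $s\in\mathrm{supp}\,F$ whose centralizer $L$ has minimal dimension. Then $R_LF\ne0$. If $y\in\Omega_s\cap\mathrm{supp}\,R_LF$, then $s+y_s\in\mathrm{supp}\,F$, and its centralizer is $Z_L(y_s)$. Minimality forces $y_s\in\mathfrak z$.

Since $R_LF$ is conic, any simple subobject $B\subset R_LF$ therefore gives a bi-orbital datum. Adjunction gives a nonzero map $I_LB\to F$. This proves (3).

### 5.3. The endomorphism algebra

By (5.1), a $K$-equivariant local system $\mathcal L$ on $S$ is the same as an $N_K(L)$-equivariant local system on $\mathfrak z^\circ\times\widetilde{\mathcal O}$. It decomposes as $\bigoplus_{\mathcal E'}\mathcal V_{\mathcal E'}\boxtimes\mathcal E'$. Here $\mathcal E'$ runs over the irreducible $K_L$-equivariant local systems on the orbits in $\widetilde{\mathcal O}$.

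If $\mathcal L\in\mathrm{Loc}_B$, the summands are permuted transitively. So $\mathcal L$ is determined by the summand $\mathcal V_{\mathcal E}\boxtimes\mathcal E$ together with the action of its stabilizer.

For each $w\in W_B$, choose a representative $\dot w$ and an isomorphism ${}^{\dot w}\mathcal E\cong\mathcal E$, making the trivial choice for $w=1$. By Schur's lemma, the action then amounts to a $W_B$-equivariant structure on $\mathcal V_{\mathcal E}$ twisted by a cocycle $\natural$. Thus
$$\omega(\mathcal L)=(\mathcal V_{\mathcal E})_s=\mathrm{Hom}_{K_L}(\mathcal E,\mathcal L|_{s+\mathcal O})$$
identifies $\mathrm{Loc}_B$ with the category of finite-dimensional $\mathcal A_B$-modules.

Let $\mathrm{Loc}_B^{\rm ch}\subset\mathrm{Loc}_B$ consist of the $\mathcal L$ with $\mathrm{IC}(\mathcal L)\in\mathcal C(G)$. It is closed under sums, subobjects and quotients, since IC extension preserves injections and surjections.

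For $\mathcal L\in\mathrm{Loc}_B^{\rm ch}$, §2.3 shows that $R_L\mathrm{IC}(\mathcal L)$ is the IC extension of $\mathbb C_{\mathfrak z}\boxtimes\mathcal L|_{s+\widetilde{\mathcal O}}$. IC extension is fully faithful, so Theorem A gives natural isomorphisms
$$\mathrm{Hom}(\mathcal M_B,\mathcal L)=\omega(\mathcal L),\qquad\mathrm{Hom}(\mathcal L,\mathcal M_B)=\omega(\mathcal L)^*.\tag{5.4}$$

Let $u\in\omega(\mathcal M_B)$ correspond to the identity. For any vector $v$ in any object of $\mathrm{Loc}_B^{\rm ch}$, there is a unique morphism from $\mathcal M_B$ sending $u$ to $v$.

Apply this to the vector $u$ in the submodule $\mathcal A_Bu$. The composite $\omega(\mathcal M_B)\to\mathcal A_Bu\subset\omega(\mathcal M_B)$ fixes $u$, so it is the identity. Hence $\omega(\mathcal M_B)=\mathcal A_B/\mathfrak a$, where $\mathfrak a=\mathrm{Ann}(u)$.

By the same property, $\mathfrak a$ kills every object of $\mathrm{Loc}_B^{\rm ch}$. In particular it is a two-sided ideal. Conversely, every finite-dimensional $\mathcal A_B/\mathfrak a$-module is a quotient of a sum of copies of $\omega(\mathcal M_B)$. Therefore
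$$\mathcal H_B=\mathcal A_B/\mathfrak a,\qquad\mathrm{Loc}_B^{\rm ch}\simeq\mathcal H_B\text{-mod},\qquad\omega(\mathcal M_B)=\mathcal H_B.\tag{5.5}$$

By (1), $\dim\mathcal H_B=\dim\mathrm{Hom}(B,R_LI_LB)=|W_B|$. The second isomorphism in (5.4) and Yoneda's lemma give $\mathcal H_B\cong\mathcal H_B^*$ as left modules. This proves (4).

By §5.2 and (5.4), the IC extensions of the simple objects of $\mathrm{Loc}_B^{\rm ch}$ are exactly the members of $\mathrm{Char}(L,B)$. Together with (3), this proves (5). ∎

*Proof of Corollary D.* We have $\mathbb F\psi A=I_{L'}B'$ for an admissible $L'$ and a simple $B'\in\mathcal C(L')$. By Theorem B for $L'$, the sheaf $B'$ is both a subobject and a quotient of the induction to $L'$ of some bi-orbital datum $(L,B)$.

The group $L$ is admissible in $G$: if $L'=Z_G(s')$ and $L=Z_{L'}(s'')$, then $L=Z_G(s'+\epsilon s'')$ for small $\epsilon\ne0$. By exactness and transitivity, $I_{L'}B'$ is both a subobject and a quotient of $\mathrm{IC}(S,\mathcal M_B)$. So it is an IC extension from $S$. ∎

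## 6. Proof of Theorem C

### 6.1. Relative rank one

Fix a root hyperplane $H$ and put $M=Z_G(H)$. Then $(L,B)$ is a bi-orbital datum for $M$. For this datum, $\mathfrak z^\circ$ is replaced by $\mathfrak z\setminus H$, and $W_B$ is replaced by the pointwise stabilizer of $H$, which is cyclic of order $e_H$.

The algebra $\mathcal A_B$ for $M$ is therefore $\mathbb C[T_H^{\pm1}]$. By (5.5) and Theorem B(4), the algebra $\mathcal H_B$ for $M$ is $\mathbb C[T_H^{\pm1}]/(p_H)$ for a unique monic $p_H$ of degree $e_H$ with $p_H(0)\ne0$. This defines $p_H$.

A path in $\mathfrak z^\circ$ from $s$ to a neighbourhood of a generic point of $H$ gives a map $\mathbb C[T_H^{\pm1}]\to\mathcal A_B$. It is well defined up to conjugation.

A root of $p_H$ gives a character sheaf $\mathrm{IC}(\mathcal L)$ on $\mathfrak m_1$. Every character sheaf is equivariant for the scaling action $t\cdot x=t^2x$. This follows from the graded Jacobson–Morozov theorem applied to its Fourier transform; see [LTVX, §1.2].

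For $e\in\mathcal O$, choose a cocharacter $h$ of $K_L$ with $h(t)e=t^2e$. Then $t\mapsto t^2s+e$ is an orbit of the cocharacter $(h^{-1},\mathrm{id})$ of $K_L\times\mathbb C^\times$. So $\mathcal L$ has trivial monodromy along it. This says $T_H^{2e_H}=1$ on $\omega(\mathcal L)$, which proves (1).

### 6.2. Codimension one

Let $f:\mathfrak g_1\to\mathfrak q=\mathfrak g_1/\!/K$ be the quotient map. It is finite on $\mathfrak z$, because $\mathfrak z$ meets the null cone only in $0$. Let $\mathfrak z''$ be the union of the intersections of pairs of distinct root hyperplanes, and put $\mathfrak q'=\mathfrak q\setminus f(\mathfrak z'')$.

**Lemma 6.1.** *Let $\mathcal L\in\mathrm{Loc}_B$. Then $\mathrm{IC}(\mathcal L)$ has nilpotent singular support over $f^{-1}(\mathfrak q')$ if and only if every $p_H(T_H)$ kills $\omega(\mathcal L)$.*

*Proof.* Every point of $\overline S\cap f^{-1}(\mathfrak q')$ is conjugate into $t+\Omega_t$ for some $t\in\mathfrak z\setminus\mathfrak z''$. Conversely, $\overline S\cap(t+\Omega_t)\subset f^{-1}(\mathfrak q')$ for such $t$. Here we use that the intersection of the root hyperplanes through a point $z\in\mathfrak z$ is $Z(Z_{\mathfrak g}(z))\cap\mathfrak g_1$. Its dimension is invariant under conjugation, and does not decrease when the centralizer shrinks.

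By (2.3), we may test nilpotency on the sets $t+\Omega_t$. If $t\in\mathfrak z^\circ$, then on $t+\Omega_t$ the complex is, up to shift, a sum of sheaves ${}^wB$. So there is no condition.

Suppose $t$ lies on exactly one hyperplane $H$, and put $M=Z_G(t)=Z_G(H)$. On $t+\Omega_t$, the complex is, up to shift, the IC extension of $\mathcal L|_{S\cap(t+\Omega_t)}$.

Sort the points of $S\cap(t+\Omega_t)$ by the centralizer of their semisimple part, and decompose $\mathcal L$ isotypically as in §5.3. This splits the local system into a direct sum of local systems supported on open and closed subsets. The summands are indexed by the $K_M$-classes of data $(L',B')$ that are $K$-conjugate to $(L,B)$ and satisfy $L'\subset M$.

The summand for $(L,B)$ is given by the restriction of $\mathcal V_{\mathcal E}$ to $(t+\Omega_t)\cap(\mathfrak z\setminus H)$. The set $(t+\Omega_t)\cap\mathfrak z$ is convex, so the inclusion into $\mathfrak z\setminus H$ is a homotopy equivalence. Hence the summand extends to an object $\mathcal L_H$ of the category $\mathrm{Loc}_B$ for $M$. Its module is $\omega(\mathcal L)$, restricted to $\mathbb C[T_H^{\pm1}]$.

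The sheaf $\mathrm{IC}(\mathcal L_H)$ is conic and invariant under translation by $H$. So it has nilpotent singular support over $t+\Omega_t$ if and only if it does everywhere. By §6.1 and (5.5), this holds if and only if $p_H(T_H)$ acts by zero.

For the summand indexed by ${}^k(L,B)$, conjugate by $k^{-1}$. This replaces $t$ by $k^{-1}t\in\mathfrak z$. By the first paragraph, this point also lies on exactly one hyperplane $H'$. So the condition for this summand is that $p_{H'}(T_{H'})$ acts by zero. ∎

### 6.3. Codimension two

**Lemma 6.2.** *Let $\mathfrak q_0\subset\mathfrak q$ be an affine open set. Let $\mathsf N$ be a coherent $K$-equivariant $D$-module on $f^{-1}(\mathfrak q_0)$, identified with its global sections. Then $\mathsf N$ has nilpotent characteristic variety if and only if each $K$-isotypic component of $\mathsf N$ is finitely generated over $\mathbb C[\mathfrak q_0]$.*

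*Proof.* Choose a $K$-stable good filtration. Put $\mathsf A=\mathbb C[f^{-1}(\mathfrak q_0)\times\mathfrak g_{-1}]^K$, graded by degree in the second variable. Then $\mathsf A_0=\mathbb C[\mathfrak q_0]$, and each isotypic component of $\mathrm{gr}\,\mathsf N$ is finitely generated over $\mathsf A$.

Suppose the characteristic variety is nilpotent. It then lies in the closed $K$-stable set
$$\Lambda=\{(x,\eta):[x,\eta]=0,\ \eta\text{ nilpotent}\}.$$
Take a point $(x,\eta)$ of minimal norm in an orbit closure in $\Lambda$. It satisfies $[x,x^*]+[\eta,\eta^*]=0$. By (2.1),
$$-|[\eta,\eta^*]|^2=|[x,\eta^*]|^2.$$
So $\eta$ is normal, and hence zero.

Therefore $\mathsf A_{>0}$ vanishes on the characteristic variety, and acts nilpotently on $\mathrm{gr}\,\mathsf N$. So the isotypic components of $\mathrm{gr}\,\mathsf N$, and hence those of $\mathsf N$, are finitely generated over $\mathsf A_0$.

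Conversely, suppose the isotypic components of $\mathsf N$ are finitely generated over $\mathsf A_0$. Then each isotypic component of $\mathrm{gr}\,\mathsf N$ lives in finitely many degrees. So the invariants of positive degree on $\mathfrak g_{-1}$ act locally nilpotently on $\mathrm{gr}\,\mathsf N$. Their common zero set is $\mathfrak g_{-1}^{\rm nil}$. ∎

We now prove (2). The relations are necessary by Lemma 6.1.

Assume that they hold. Let $\mathsf N$ be the regular holonomic $D$-module corresponding to $\mathrm{IC}(\mathcal L)$. Let $\mathsf N_\tau$ be an isotypic component, viewed as a quasi-coherent sheaf on $\mathfrak q$. By Lemmas 6.1 and 6.2, $\mathsf N_\tau$ is coherent on $\mathfrak q'$.

Since $\mathsf N$ is an IC extension, the support of any nonzero submodule is a union of components of $\overline S$. Each component has dense image in $f(\mathfrak z)$. So every nonzero element of $\mathsf N_\tau$ has support exactly $f(\mathfrak z)$. Consequently:

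- $\mathsf N_\tau$ embeds in $\Gamma(\mathfrak q',\mathsf N_\tau)$;
- its only possible associated point is the generic point of $f(\mathfrak z)$.

We use Grothendieck's finiteness theorem [EGA, §5.11]. It says that the direct image of a coherent sheaf under an open embedding of varieties is coherent, provided the complement has codimension at least two in the closure of each associated point. It applies here, because $f(\mathfrak z'')$ has codimension at least two in $f(\mathfrak z)$.

So $\Gamma(\mathfrak q',\mathsf N_\tau)$ is finitely generated over $\mathbb C[\mathfrak q]$, and so is its submodule $\mathsf N_\tau$. By Lemma 6.2, $\mathrm{IC}(\mathcal L)$ has nilpotent singular support. This proves (2). Together with (5.5), it gives (3).

### 6.4. The split case

Put $\mathbf H=\mathcal A_B/(p_H(T_H))_H$. The algebra $\mathcal A_B$ is graded by $W_B/W_B^0$, and the relations lie in its neutral component. So $\mathbf H$ is a crossed product of its neutral component $\mathbf H^0$ by $W_B/W_B^0$.

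Under the hypothesis of (4), $\mathbf H^0$ is a nonzero quotient of the untwisted group algebra of $\pi_1(\mathfrak z^\circ/W_B^0)$. If $e_H=1$, a meridian of $H$ maps to a nonzero scalar in $\mathbf H^0$.

The space $\mathfrak z^\circ/W_B^0$ is a hypersurface complement in the affine space $\mathfrak z/W_B^0$. Its first homology is free on the meridians of the components. After twisting by a character, we may therefore assume that all these scalars are $1$.

Then $\mathbf H^0$ is a quotient of the group algebra of the braid group of $W_B^0$, in which each braid reflection satisfies a relation of degree $e_H$. So it is a quotient of a Hecke algebra of $W_B^0$ in the sense of [BMR]. Every such complex Hecke algebra has dimension $|W_B^0|$ [E].

Thus $\dim\mathbf H\le|W_B|=\dim\mathcal H_B$. Since $\mathbf H$ surjects onto $\mathcal H_B$, the two are equal, and $\mathbf H^0$ is the whole Hecke algebra of $W_B^0$. This proves (4). ∎
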